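\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_\theta}
\newcommand{\Zeq}{Z^{\mathrm{eq}}}

\begin{document}

\title[Positively curved $4$-manifolds with large finite symmetry]{The Euler characteristic of positively curved $4$-manifolds with large finite symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed simply connected $4$-manifold with non-negative sectional curvature. We prove that $\chi(M)\le 4$ as soon as $M$ has a finite isometry group of order at least a universal constant $C$. This bound is sharp even in positive curvature: for every $n$ we construct a positively curved metric on $S^2\times S^2$ with an isometry of order $n$. Thus the Hsiang--Kleiner theorem does not extend to large finite groups. As an application we determine, for each value of $\chi$, exactly which groups of odd order at least $C$ act isometrically on a closed oriented positively curved $4$-manifold.
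\end{abstract}
\maketitle

\section{Introduction}

Few manifolds are known to carry positive sectional curvature, and much of what is known about the obstructions assumes some symmetry. In dimension four the model result is due to Hsiang and Kleiner \cite{HK}: a closed oriented positively curved $4$-manifold with an isometric circle action has $\chi\le3$, and so is homeomorphic to $S^4$ or $\CP^2$. In non-negative curvature the corresponding bound is $\chi\le4$, by Kleiner \cite{Kl} and Searle--Yang \cite{SY}; see Grove--Wilking \cite{GW} for the smooth classification. Brendle and Hung \cite{BH} recently answered Hopf's question by finding a positively curved metric on $S^2\times S^2$ (cf.\ also \cite{FW}, \cite{BQ}, \cite{CGS}). The isometry group of any such metric is finite. This paper is concerned with the following question.

\smallskip
{\it How much of these theorems survives when the circle is replaced by a finite group of large order?}
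\smallskip

Yang \cite{Ya} obtained $\chi\le7$ for groups of large prime order. Fang \cite[Corollary 4.3]{Fa} proved $\chi\le7$ for all large groups in positive curvature, and derived from it a description of the groups of odd order. Kim and Lee \cite{KL} reached the same bound for large cyclic groups in non-negative curvature, under a restriction on the fixed surfaces. Hicks \cite{Hi} proved $\chi\le5$ when the group is $\Z_p\times\Z_p$ with $p$ large, or when the group is large and the metric is pinched. We find the optimal bound.

All actions below are effective. Let $b$ be Gromov's bound for the second Betti number of a closed non-negatively curved $4$-manifold, and put $C=10^{18}\,(2b)!$. This is smaller than the constant used in \cite{Fa}.

\begin{thm}\label{A}
Let $M$ be a closed simply connected $4$-manifold with non-negative sectional curvature, and let $G$ be a finite group of isometries of $M$. If $|G|\ge C$, then $\chi(M)\le4$. Hence $M$ is homeomorphic to $S^4$, $\CP^2$, $S^2\times S^2$, $\CP^2\#\CP^2$ or $\CP^2\#\overline{\CP}{}^2$.
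\end{thm}

All five manifolds have non-negatively curved metrics with circle symmetry \cite{Ch}, so the list cannot be shortened. In positive curvature one might expect the stronger conclusion $\chi\le3$ of Hsiang and Kleiner. This is false.

\begin{thm}\label{B}
For every $n\ge1$ there is a metric of positive sectional curvature on $S^2\times S^2$ which is invariant under the simultaneous rotation of both factors through the angle $2\pi/n$.
\end{thm}

For groups of odd order, the setting of the main theorems of \cite{Fa}, the two results lead to a necessary and sufficient condition.

\begin{thm}\label{C}
Let $G$ be a finite group of odd order $|G|\ge C$. Then $G$ acts isometrically on some closed oriented positively curved $4$-manifold of Euler characteristic $\chi$ if and only if one of the following holds:

(1.3.1) $\chi=2$ and $G$ is abelian of rank at most $2$;

(1.3.2) $\chi=3$ and $G$ is isomorphic to a subgroup of $PU(3)$;

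(1.3.3) $\chi=4$ and $G$ is cyclic.
\end{thm}

In (1.3.2) one cannot require the metacyclic presentation stated in the arXiv version of \cite[Theorem 1.1]{Fa}, as the subgroups $(\Z_p\times\Z_p)\rtimes\Z_3$ of $PU(3)$ show. We do not decide whether $\CP^2\#\CP^2$ or $\CP^2\#\overline{\CP}{}^2$ can occur in (1.3.3). To our knowledge it is open whether they carry positive curvature at all.

The proof of Theorem \ref{A} (\S3, \S4) uses the angle counting of \cite{HK}. As in the circle case \cite{Kl}, \cite{SY}, five fixed points give a borderline configuration. We show that the contradiction persists under small errors, with no control on the ratios of the distances. We also replace the soul argument for fixed surfaces by a scale invariant inequality.

The proof of Theorem \ref{B} (\S5, \S6) perturbs the Cheeger--M\"uter metric \cite{Ch}, \cite{Mu}, whose flat planes are tangent to tori indexed by the great circles of $S^2$. Two ideas are borrowed. The first is to minimize over nearby planes and to use a second variation which is positive on most tori; it is due to Brendle and Hung \cite{BH}, and Proposition \ref{second} is a variant of \cite[Proposition 2.1]{FW}. The second, due to Fang and Wu \cite{FW}, is to deform the background so that the flats drift away from the remaining tori. Their drift comes from a left invariant metric on $SO(3)$, and such a metric is axially symmetric as soon as it is invariant under a rotation of order at least $3$. We produce the drift instead from two sources that allow any $n$: a geodesic flow on $S^2$, and a contact twist in the gluing of two disc bundles. Theorem \ref{C} is proved in \S7.

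\section{Preparations}

We use Toponogov's theorem in the following form. If $\sec\ge0$, $v$ is the initial direction of a minimal geodesic from $x$ to $y$, and $w\in T_xM$, then
\begin{equation}\label{top}
|y\,\exp_xw|^2\le|xy|^2+|w|^2-2|xy|\langle v,w\rangle .
\end{equation}
We also use the Lefschetz formula: if a finite cyclic group acts smoothly on a closed manifold $M$ and trivially on its homology, then its fixed point set has Euler characteristic $\chi(M)$. The remaining quoted results are these.

\begin{thm}[\cite{Gr}, \cite{Mi}]\label{gro}
There is a number $b$ such that $b_2(M)\le b$ for every closed non-negatively curved $4$-manifold $M$. A finite subgroup of $GL(b,\Z)$ has order at most $(2b)!$.
\end{thm}

\begin{thm}[\cite{Fr}]\label{fra}
Any two closed totally geodesic surfaces in a closed positively curved $4$-manifold intersect.
\end{thm}

\begin{thm}\label{groups}
Let a finite group $G$ act smoothly on a closed simply connected $4$-manifold $M$, and trivially on its homology.

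(2.3.1) {\rm\cite{CKS}} If $b_2(M)=0$, then $G$ embeds in $SO(5)$.

(2.3.2) {\rm\cite{HL}, \cite{Wi}} If $b_2(M)=1$, then $G$ embeds in $PU(3)$.

(2.3.3) {\rm\cite{Mc}} If $b_2(M)\ge3$, then $G$ is abelian of rank at most $2$.
\end{thm}

\begin{thm}[Funk, cf.\ \cite{He}]\label{funk}
For every smooth even function $L$ on $S^2$ there is a unique smooth even function $\lambda$ whose mean over the great circle $S^2\cap q^\perp$ is $L(q)$ for all $q\in S^2$.
\end{thm}

\section{Angle estimates}

In this section $M$ is a closed oriented $4$-manifold with $\sec\ge0$, and $\Gamma$ is a cyclic group of orientation preserving isometries of order $m\ge3$. The components of its fixed point set are points and totally geodesic surfaces. On the normal planes of a fixed surface $\Gamma$ acts faithfully by rotations.

For unit vectors $v,w$ at a fixed point put $\angle_\Gamma(v,w)=\min_{g\in\Gamma}\angle(v,gw)$. If $x,y,y'$ are fixed points, let $\theta_x(y,y')$ be the angle at $x$ of the Euclidean triangle with the same side lengths. Since $\Gamma$ permutes the minimal geodesics between fixed points, \eqref{top} gives
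\begin{equation}\label{comp}
\theta_x(y,y')\le\angle_\Gamma(v,v')
\end{equation}
for the directions $v,v'$ of any minimal geodesics from $x$ to $y,y'$.

We call an isolated fixed point $x$ {\it thin} if there is a map $v\mapsto\hat v$ from the unit sphere of $T_xM$ to the unit sphere $S^2$ such that
$$\angle_\Gamma(v,w)\le d(v,w)+\pi/\sqrt m,\qquad\text{where } d(v,w)=\tfrac12\angle(\hat v,\hat w).$$
Note that $d\le\pi/2$, and that every triple has $d$-perimeter at most $\pi$.

\begin{lem}\label{thin}
An isolated fixed point is thin, or lies on a surface fixed by a subgroup of order at least $\sqrt m$.
\end{lem}

\begin{proof}
The isotropy representation embeds $\Gamma$ in the torus $(\mathbb R/2\pi\Z)^2$ acting on $\mathbb C^2$. By comparing areas, some $g\ne1$ has rotation angles $(\alpha,\beta)$ with $|\alpha|,|\beta|\le2\pi/\sqrt m$. If one angle is zero, then $g$ fixes a surface through the point and has order at least $\sqrt m$.

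Otherwise let $H$ be the closure of the one-parameter group $t(\alpha,\beta)$. Rounding $t$ to an integer moves a unit vector by at most $\pi/\sqrt m$, so $\angle_\Gamma$ exceeds the distance in $S^3/H$ by at most $\pi/\sqrt m$. If $H$ is the whole torus, $S^3/H$ is an interval of length $\pi/2$. If $H$ is a circle with coprime weights $k,l\neq0$, then $S^3/H$ has the metric
$$dr^2+\frac{\sin^2r\cos^2r}{k^2\cos^2r+l^2\sin^2r}\,d\vartheta^2\ \le\ dr^2+\sin^2r\cos^2r\,d\vartheta^2,$$
where $0\le r\le\pi/2$ and $\vartheta\in\mathbb R/2\pi\Z$. In both cases $S^3/H$ is the image of the sphere of radius $1/2$ under a $1$-Lipschitz map. Take $\hat v$ to be any preimage of the orbit of $v$.
\end{proof}

\begin{lem}\label{anti}
Let $n_1,\dots,n_4\in S^2$, $d_{ij}=\frac12\angle(n_i,n_j)$ and $\Delta=2\pi-\sum_{i<j}d_{ij}$. Then $\Delta\ge0$. If $\Delta\le0.003$, then for each $i$ there is a $j$ with $d_{ij}>\pi/2-0.1$.
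\end{lem}

\begin{proof}
Write $\arcsin s=\sum_{k\ge0}c_ks^{2k+1}$ on $[-1,1]$. Here $c_k=\binom{2k}k4^{-k}(2k+1)^{-1}$, and $c_k\ge\frac16k^{-3/2}$ for $k\ge1$. Summing $d_{ij}=\frac\pi4-\frac12\arcsin\langle n_i,n_j\rangle$ over all sixteen ordered pairs gives
$$\Delta=\tfrac14\sum_kc_k|T_k|^2,\qquad T_k=\sum_jn_j^{\otimes(2k+1)}.$$
Suppose $d_{ij}\le\pi/2-0.1$ for all $j$. Pairing $T_k$ with $n_i^{\otimes(2k+1)}$ yields $|T_k|\ge1-3(\cos0.2)^{2k+1}\ge\frac12$ for $k\ge45$. Hence $\Delta\ge1/(48\sqrt{45})>0.003$.
\end{proof}

\begin{prop}\label{five}
If $m\ge10^9$, there are at most four thin fixed points.
\end{prop}

\begin{proof}
Suppose there are five, and put $\delta=\pi/\sqrt m<10^{-4}$. At each of them, $x$, choose minimal geodesics to the other four. Write $d_x(y,y')$ for the value of $d$ on two of their directions, and $\Delta_x$ for the number in Lemma \ref{anti}. By \eqref{comp} the thirty numbers $d_x-\theta_x+\delta$ are non-negative. The thirty comparison angles add up to $10\pi$, so
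$$\sum_x\Delta_x+\sum(d_x-\theta_x+\delta)=30\delta<0.003 .$$
Thus $\Delta_x<0.003$ and $d_x<\theta_x+0.003$. The four triples of directions at $x$ have total perimeter $4\pi-2\Delta_x$, so each has perimeter at least $\pi-0.006$.

Let $P,Q$ be two of the five points at maximal distance, and scale so that $|PQ|=1$. For any third point $y$, the law of cosines and $|Qy|\le1$ give
\begin{equation}\label{long}
|Py|\le2\cos\theta_P(Q,y),
\end{equation}
and likewise with $P$ and $Q$ exchanged. By Lemma \ref{anti} there is a point $P'\ne P,Q$ with $\theta_P(Q,P')>\pi/2-0.103$, so $|PP'|<0.206$. Similarly there is $Q'\ne P,Q$ with $|QQ'|<0.206$. Clearly $P'\ne Q'$. Let $y$ be the fifth point.

We have $\theta_P(Q,Q')\le\arcsin0.206<0.208$, so $d_P(Q,Q')<0.211$. The perimeter of the triple $Q,Q',y$ at $P$ then gives
$$d_P(Q,y)>\pi-0.006-0.211-\pi/2 .$$
Hence $\theta_P(Q,y)>\pi/2-0.22$, and $|Py|<0.44$ by \eqref{long}. By symmetry $|Qy|<0.44$. This contradicts $|PQ|=1$.
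\end{proof}

Now let $\Sigma$ be a fixed surface and $f$ the distance from $\Sigma$. Let $\eta$ be the direction of a minimal geodesic from $p\in\Sigma$ to any point $y$, and let $\eta^\perp$ be its component normal to $\Sigma$. Applying \eqref{top} with $w=|py|(\eta-\eta^\perp)$, for which $\exp_pw\in\Sigma$, we get
\begin{equation}\label{normal}
f(y)\le|py|\,|\eta^\perp|.
\end{equation}

\begin{lem}\label{conc}
Let $x\neq y$ be fixed points outside $\Sigma$. Let $\alpha_x$ be the angle at $x$ between any minimal geodesic to $y$ and any minimal geodesic to $\Sigma$, and define $\alpha_y$ in the same way. Then
$$f(y)\cos\frac\pi m\le f(x)-|xy|\cos\alpha_x,\qquad \cos\alpha_x+\cos\alpha_y\le2\tan\frac\pi{2m}.$$
\end{lem}

\begin{proof}
Put $\ell=|xy|$ and $u=f(x)-\ell\cos\alpha_x$. Let $p\in\Sigma$ be the end of the chosen geodesic from $x$, and $\xi$ its direction at $p$, which is normal to $\Sigma$. After applying an element of $\Gamma$, the direction $\eta$ from $p$ to $y$ satisfies $\langle\xi,\eta\rangle\ge|\eta^\perp|\cos(\pi/m)$. By \eqref{top} at $p$ and at $x$, and by \eqref{normal},
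\begin{align*}
\ell^2&\le f(x)^2+|py|^2-2f(x)f(y)\cos(\pi/m),\\
|py|^2&\le f(x)^2+\ell^2-2f(x)\ell\cos\alpha_x .
\end{align*}
The sum of these is the first assertion; in particular $u\ge0$. The second line also gives $f(y)^2\le u^2+\ell^2$. Therefore $f(y)-u$ is bounded both by $u/\cos(\pi/m)-u$, which increases with $u$, and by $\sqrt{u^2+\ell^2}-u$, which decreases. The two bounds agree at $u=\ell\cot(\pi/m)$, with value $\ell\tan(\pi/2m)$. So
$$f(y)-f(x)\le\ell\,\bigl(\tan(\pi/2m)-\cos\alpha_x\bigr).$$
Add the same inequality with $x$ and $y$ exchanged.
\end{proof}

The $\Gamma$-orbit of a vector normal to a fixed component has sum zero. So if one of the two directions defining $\alpha_x$ is normal to the component of $x$, we can choose the geodesics so that $\cos\alpha_x\ge0$.

\begin{prop}\label{surf}
(3.5.1) If $m\ge6$ and $\Gamma$ fixes two surfaces, it has no other fixed points.

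(3.5.2) If $m\ge30000$ and $\Gamma$ fixes a surface, it has at most two thin fixed points.
\end{prop}

\begin{proof}
(3.5.1) Let $\Sigma,\Sigma'$ be the two surfaces, $D$ their distance and $f$ the distance from $\Sigma$. Apply the first inequality of Lemma \ref{conc} at a point of $\Sigma'$ closest to $\Sigma$, with $\cos\alpha_x\ge0$. It shows that $f\le D/\cos(\pi/m)$ on $\Sigma'$.

Suppose there is a third component, and let $x$ in it and $y\in\Sigma'$ realize its distance from $\Sigma'$. Let $\eta$ be the direction from $y$ to a closest point of $\Sigma$. By \eqref{normal} for $\Sigma'$, the component of $\eta$ normal to $\Sigma'$ has length at least $D/f(y)\ge\cos(\pi/m)$. The direction from $y$ to $x$ is normal to $\Sigma'$, so after rotating it by $\Gamma$ we have $\cos\alpha_y\ge\cos^2(\pi/m)$. We may also arrange $\cos\alpha_x\ge0$. Lemma \ref{conc} now gives $\cos^2(\pi/m)\le2\tan(\pi/2m)$, which is false for $m\ge6$.

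(3.5.2) Suppose there are three thin points. At one of them let $v,v'$ be directions to the other two, and $w$ a direction to the surface. In Lemma \ref{conc} we may take $\alpha_x=\angle_\Gamma(v,w)$ and $\cos\alpha_y\ge0$. This gives $\angle_\Gamma(v,w)\ge\pi/2-0.01$, and the same holds for $v'$. Since $\pi/\sqrt m<0.02$, the perimeter bound yields $\angle_\Gamma(v,v')<0.1$. By \eqref{comp} all three angles of a Euclidean triangle are less than $0.1$, a contradiction.
\end{proof}

\section{Proof of Theorem 1.1}

\begin{prop}\label{cyc}
Let $M$ be a closed oriented $4$-manifold with $\sec\ge0$. If a cyclic group $\Gamma$ of order at least $10^9$ acts isometrically on $M$ and trivially on homology, then $\chi(M)\le4$.
\end{prop}

\begin{proof}
Suppose $\chi(M)\ge5$. The fixed point set of each non-trivial subgroup has Euler characteristic at least $5$, and a connected surface contributes at most $2$. By (3.5.1), no subgroup of order at least $6$ fixes two surfaces.

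Suppose a subgroup of order at least $30000$ fixes a surface. It then has at least three isolated fixed points. They are thin, since otherwise Lemma \ref{thin} gives a subgroup of order at least $\sqrt{30000}$ fixing a second surface. This contradicts (3.5.2).

So no such subgroup fixes a surface. Then $\Gamma$ has at least five isolated fixed points, and all are thin by Lemma \ref{thin}, as $\sqrt{10^9}>30000$. This contradicts Proposition \ref{five}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $b_2(M)\ge3$, and let $G_0$ be the kernel of the action of $G$ on $H_2(M;\Z)$. It preserves the intersection form, hence the orientation. By Theorem \ref{gro}, $|G_0|\ge10^{18}$. By (2.3.3), $G_0$ has an element of order at least $10^9$, contrary to Proposition \ref{cyc}. Thus $b_2(M)\le2$, and the list follows from Freedman's classification \cite{Fre}.
\end{proof}

\section{Lemmas on the Cheeger--M\"uter metric}

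In \S5 and \S6, $M=S^2\times S^2$, and $\Z_n$ rotates both factors about a unit vector $e\in\mathbb R^3$. Following \cite{BH}, write
$$p_1=\cos\theta\,q_1-\sin\theta\,q_2,\qquad p_2=\cos\theta\,q_1+\sin\theta\,q_2,$$
with $(q_1,q_2,q_3)\in Y=SO(3)$ and $0\le\theta\le\pi/2$. The values $\theta=0,\pi/2$ give the diagonal and the antidiagonal. Define vector fields on $Y$ by $E_iq_j=q_i\times q_j$, so that $[E_1,E_2]=E_3$ cyclically, and let $\sigma_i$ be the dual forms. We put
$$R=E_3,\qquad\sigma=\sigma_3,\qquad z_i=\langle q_i,e\rangle,\qquad z=z_3 .$$
The Cheeger deformation of half the product metric along the diagonal $SO(3)$-action is the $O(3)$-invariant metric
\begin{gather*}
g=d\theta^2+a^2\sigma_1^2+b^2\sigma_2^2+c^2\sigma^2,\\
a^2=\frac{\sin^2\theta}{1+\sin^2\theta},\qquad b^2=\frac{\cos^2\theta}{1+\cos^2\theta},\qquad c^2=\frac12 .
\end{gather*}

For $q\in S^2$ let $\TT_q=(S^2\cap q^\perp)^2$. Write $\varphi-\theta$ and $\varphi+\theta$ for the angles of $p_1$ and $p_2$ along the great circle. Then $R=\partial_\varphi$, and the induced metric is $c^2d\varphi^2+d\theta^2$. The torus is flat, and it is totally geodesic because it is the fixed point set of a reflection. It is the union of the two cylinders on which $q_3=\pm q$.

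The tangent planes of these tori form a compact $4$-dimensional submanifold $Z$ of the Grassmann bundle, fibred by the tori over $\mathbb RP^2$. On $Z$ the objects $z,R,\pt$ are smooth up to a common sign, and we pass to the double cover without comment. Let $\Zeq=\{z=0\}\subset Z$. It consists of the tori through the four fixed points $(\pm e,\pm e)$.

\begin{lem}[cf.\ \cite{Mu}, \cite{BH}, \cite{FW}]\label{bott}
The function $\sec_g$ vanishes on $Z$ and is bounded below by a positive multiple of the squared distance from $Z$.
\end{lem}

\begin{proof}
The metric $g$ is a quotient of the product of $M$ with a positively curved $SO(3)$. Let $v=(v_1,v_2)$, $w=(w_1,w_2)$ be orthonormal for the product metric, and put $\mu(v)=p_1\times v_1+p_2\times v_2$. By O'Neill's formula, the curvature of the Cheeger reparametrization of their span is at least a fixed multiple of
$$|v_1\times w_1|^2+|v_2\times w_2|^2+|\mu(v)\times\mu(w)|^2 .$$
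The reparametrization fixes each plane of $Z$. The sum of the first two terms vanishes non-degenerately along the planes spanned by vectors $(v_1,0)$ and $(0,w_2)$. On the manifold of these planes, the pair of lines $[p_1\times v_1]$, $[p_2\times w_2]$ defines a submersion. So the last term vanishes non-degenerately where the two lines coincide, which is $Z$.
\end{proof}

Fix a tubular neighbourhood of $Z$. If a metric $G$ is $C^\infty$-close to $g$, then $\sec_G$ has a unique, non-degenerate minimum on each normal disc. Its value is a smooth function $U$ on $Z$, the {\it reduced curvature}, and $U>0$ implies $\sec_G>0$. If $r$ is the differential of $\sec_G$ along the disc at its centre, Taylor's formula gives
\begin{equation}\label{red}
U=\sec_G|_Z-(\text{a quadratic form in }r),
\end{equation}
where the form depends smoothly on all parameters. The same holds if $Z$ and its discs are moved slightly.

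The next two formulas hold for any contact form $\sigma$ on $Y$ with Reeb field $R$. On $Y\times(0,\pi/2)$ put
$$\cT=\operatorname{span}(R,\pt),\qquad\cN=\ker\sigma\cap\ker d\theta .$$
The fields $R$ and $\pt$ commute and preserve $\cN$. So if $\cT\perp\cN$ for $G$, the leaves of $\cT$ have second fundamental form
\begin{equation}\label{II}
G(\II(X,X'),\nu)=-\tfrac12\,\nu\bigl(G(X,X')\bigr),\qquad X,X'\in\{R,\pt\},\ \nu\in\cN .
\end{equation}
The first variation of the Gauss curvature of the flat leaf metric $c^2\sigma^2+d\theta^2$ in the direction of a tensor $k$ is
\begin{equation}\label{L}
\cL k=-\pt^2\,k(R,R)+2R\pt\,k(R,\pt)-R^2\,k(\pt,\pt).
\end{equation}

We now define a circle invariant perturbation. Let $s$ be a smooth function of $\cos2\theta$, and put $f=-2cbs$ and $\xi=f(\theta)z_2$. Then
\begin{equation}\label{par}
f/\cos\theta\ \text{ and }\ f'/\sin\theta\ \text{ are smooth functions of }\cos2\theta .
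\end{equation}
Hence $\pt\xi=f'z_2$ and $R\xi=-fz_1$ are smooth on $M$. The $\mathbb R^3$-valued forms $\mu_\pm=\frac12(p_2\times dp_2\pm p_1\times dp_1)$ equal $\sigma q_3$ and $d\theta\,q_3$ on $\cT$, and take values in $q_3^\perp$ on $\cN$. Put
\begin{equation}\label{gt}
g^t=g-|\mu_-|^2+\bigl|(1+t\,\pt\xi)\mu_-+t(R\xi)\mu_+\bigr|^2 .
\end{equation}
For small $t$ this is a smooth metric, invariant under the group $O(2)$ fixing $e$. It has $\cT\perp\cN$, and on the leaves it equals
$$c^2\sigma^2+(d\theta+t\,d_\cT\xi)^2,\qquad d_\cT\xi=(R\xi)\sigma+(\pt\xi)d\theta .$$
This leaf metric is flat, since $d_\cT\xi$ is the differential of $\xi$ along the leaves.

\begin{prop}\label{second}
For a suitable $s$, the reduced curvature of $g^t$ is $t^2Qz^2+O(t^3)$, where $Q$ is a positive smooth function of $\cos2\theta$.
\end{prop}

\begin{proof}
The leaves are flat and $\II=O(t)$, so $\sec_{g^t}=O(t^2)$ on $Z$. The coefficient of $t^2$ in $U$ therefore does not depend on the choice of transverse discs. By continuity it suffices to compute it for $0<\theta<\pi/2$, where we may use the Grassmann fibres.

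Let $e_1=E_1/a$, $e_2=E_2/b$, $e_3=R/c$, $e_4=\pt$. Along a torus $e_1,e_2$ are parallel in the direction $e_4$, and by Koszul's formula
$$\nabla_{e_3}e_1=we_2,\quad\nabla_{e_3}e_2=-we_1,\qquad w=\frac{a^2+b^2-c^2}{2abc}=\frac{3c}2\,ab .$$
We have $E_1z_2=z$, $E_2z_1=-z$ and $E_1z_1=E_2z_2=0$. So \eqref{II} gives, up to $O(t^2)$,
$$\II_{33}=0,\qquad\II_{34}=tzs\,e_2,\qquad\II_{44}=tz\,\frac{2c(bs)'}a\,e_1 .$$
Let $u,v\in\cN$. By the Gauss and Codazzi equations, the plane spanned by $e_3+tu$ and $e_4+tv$ has curvature
\begin{equation}\label{quad}
t^2\bigl[z^2s^2+2z(\rho u_2+wsv_1)+H(u,v)\bigr]+O(t^3).
\end{equation}
Here, with $\kappa=(1+\sin^2\theta)/(1+\cos^2\theta)$,
$$\rho=\frac{2cw(bs)'}a-s'=-\frac\kappa2s'+\frac32bb's,$$
and $H\ge0$ is the quadratic part of $\sec_g$. In terms of the curvature tensor of $g$,
\begin{align*}
H={}&\langle\Rm(u,e_4)e_4,u\rangle+\langle\Rm(v,e_3)e_3,v\rangle\\
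&+2\langle\Rm(u,v)e_4,e_3\rangle+2\langle\Rm(u,e_4)v,e_3\rangle .
\end{align*}
Koszul's formula shows that the terms of $H$ containing $v_1$ are $(w^2+\kappa)v_1^2+2mu_2v_1$, where
\begin{gather*}
w^2+\kappa=\sec_g(e_1,e_3)=w^2+\frac{c^2-b^2}{a^2c^2},\\
m=\frac1b\Bigl(\frac{a^2-b^2+c^2}{2ac}\Bigr)'-w'=\frac{c\,(4+7\sin^2\theta)}{2(1+\sin^2\theta)^{1/2}(1+\cos^2\theta)^{3/2}} .
\end{gather*}

Choose $s$ so that $\rho=mws/(w^2+\kappa)$, that is,
$$\frac{s'}s=\frac1\kappa\Bigl(3bb'-\frac{2mw}{w^2+\kappa}\Bigr).$$
The right side is $\sin2\theta$ times a smooth function of $\cos2\theta$. So there is a positive solution $s$ which is a smooth function of $\cos2\theta$. With this choice the bracket in \eqref{quad} is critical, hence minimal, at $u=0$, $v=-zws(w^2+\kappa)^{-1}e_1$. Its value there is $Qz^2$ with $Q=s^2\kappa/(w^2+\kappa)>0$.
\end{proof}

\section{Proof of Theorem 1.2}

Replacing $n$ by $2n$, we assume that $n$ is even. It remains to gain curvature on $\Zeq$. We do so by deforming $g^t$ with a second parameter $\eps\ge0$. All families below are smooth in their parameters, and the estimates in Step 1 hold with all derivatives.

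\medskip\noindent{\bf Step 1. The gluing map.}
Use the height $z$ and the longitude $\psi$ as coordinates on the sphere of vectors $q_3$. Choose smooth even $\Z_n$-invariant functions $L,F$ on it with
$$L=\cos n\psi,\qquad F=\sin n\psi\qquad\text{for }|z|\le\tfrac12 .$$
Let $\lambda$ be given by Theorem \ref{funk}. It is $\Z_n$-invariant by uniqueness. Let $\hat g_\eps$ be $e^{2\eps\lambda}$ times the round metric of $S^2$. We identify $Y$ with its unit tangent bundle, by sending a frame to the vector $y=e^{-\eps\lambda}q_2$ at $q_1$. The Liouville form is $\sigma_\eps=e^{\eps\lambda}\sigma$. Its Reeb field $R_\eps$ generates the geodesic flow $\Phi^\eps$.

A bar will denote the mean over the $R$-orbits, so that $\bar\lambda=L$. A smooth function on $Y$ with zero means is the $R$-derivative of a unique smooth function with zero means.

Let $X_J$ be the contact field with $\sigma(X_J)=J$. Then $R_\eps=R-\eps X_\lambda+O(\eps^2)$. Since $RF=0$, the field $X_F$ commutes with $R$, and it projects to the Hamiltonian field of $F$. For $|z|\le\frac12$ this projection is $\pm F'(\psi)\partial_z$. The skew symmetry of $\sigma([X_\lambda,X_F])$ gives $X_\lambda F=F\,R\lambda-X_F\lambda$, which has mean $-X_FL$. So there is a $\Z_n$-invariant function $F_1$ with
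$$R_\eps(F+\eps F_1)=\eps X_FL+O(\eps^2).$$
Note that $X_FL=0$ for $|z|\le\frac12$.

Consider the contact field of $\sigma_\eps$ with Hamiltonian $F+\eps F_1$. The Lie derivative of $\sigma_\eps$ along it is $R_\eps(F+\eps F_1)\,\sigma_\eps$. Let $\Theta_\eps$ be its time $\eps$ map, and put $\Psi_\eps=\Phi^\eps_{\pi/2}\circ\Theta_\eps$. This is a $\Z_n$-equivariant contactomorphism, and
\begin{equation}\label{mis}
\Psi_\eps^*\sigma_\eps=
\begin{cases}(1+O(\eps^2))\,\sigma_\eps&\text{on }Y,\\ (1+O(\eps^3))\,\sigma_\eps&\text{for }|z|\le\frac14 .\end{cases}
\end{equation}

\medskip\noindent{\bf Step 2. The deformed metrics.}
Take two copies $D_-,D_+$ of the open disc bundle of radius $\pi/2$ in $(TS^2,\hat g_\eps)$. For $0<\theta<\pi/2$, glue $\theta y\in D_-$ to $(\frac\pi2-\theta)\Psi_\eps(y)\in D_+$. For $\eps=0$ the result is $M$, with $D_-$ and $D_+$ the complements of the antidiagonal and of the diagonal. As $\Psi_\eps$ is equivariantly isotopic to $\Psi_0$, we identify the result with $M$ for all small $\eps$, equivariantly and smoothly in $\eps$.

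For $\eps=0$, a smooth $SO(3)$-invariant tensor on $D_\pm$ has coefficients depending only on $\theta$ in the canonical frame of the unit tangent bundle, completed by $\pt$. The same coefficients in the canonical frame of $\hat g_\eps$ define a tensor which is again smooth across the zero section. Indeed, once $TD_\pm$ is split by the Levi-Civita connection, both tensors are described by the same smooth $SO(2)$-equivariant map on a disc in $\mathbb R^2$. In this way we transfer $g$, $|\mu_\pm|^2$ and $\langle\mu_+,\mu_-\rangle$ to $D_\pm$.

Let $V$ be the round gradient of the height function $x\mapsto\langle x,e\rangle$ on $S^2$. For a unit vector $y$ at $x$ put
$$\xi_-=f(\theta)\,\hat g_\eps(V,y)\ \text{ on }D_-,\qquad\xi_+=f(\theta)\langle x,e\rangle\ \text{ on }D_+ .$$
Both equal $\xi$ when $\eps=0$. Since $V$ is conformal for $\hat g_\eps$, the function $R_\eps\,\hat g_\eps(V,y)$ depends only on $x$. Together with \eqref{par}, this shows that $\pt\xi_\pm$ and $R_\eps\xi_\pm$ are smooth on $D_\pm$. So \eqref{gt} defines smooth metrics
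$$c^2\sigma_\eps^2+(d\theta+t\,d_\cT\xi_\pm)^2+\gamma_\pm$$
on $D_\pm$, where $\gamma_\pm$ is a metric on $\cN$ and $\cT\perp\cN$.

Let $h(\theta)$ be a cutoff function with $h=0$ for $\theta\le\pi/6$ and $h=1$ for $\theta\ge\pi/3$. On the overlap we use the coordinates of $D_-$. The two contact forms $\sigma_\eps$ and $\Psi_\eps^*\sigma_\eps$ are proportional, so they define the same $\cN$. Put
$$\hat\sigma=(1-h)\sigma_\eps+h\Psi_\eps^*\sigma_\eps,\quad\hat\xi=(1-h)\xi_-+h\xi_+,\quad\hat\gamma=(1-h)\gamma_-+h\gamma_+ .$$
Let $\hat R$ be the Reeb field of $\hat\sigma$ at each level $\theta$, and let $\cT=\operatorname{span}(\hat R,\pt)$. We define
$$G_{t,\eps}=c^2\hat\sigma^2+(d\theta+t\,d_\cT\hat\xi)^2+\hat\gamma,\qquad\cT\perp\cN .$$
This is a smooth $\Z_n$-invariant metric, and $G_{t,0}=g^t$.

Near the zero sections, $\cT$ is spanned by the horizontal and vertical lifts of $y$. So the closure $Z_\eps$ of the set of planes $\cT$ is a smooth family of submanifolds of the Grassmann bundle, with $Z_0=Z$. We identify $Z_\eps$ with $Z$, equivariantly and smoothly in $\eps$. Then $\hat R$ and $\pt$ become $\eps$-dependent vector fields on $Z$. By \eqref{mis} their bracket is $O(\eps^2)$, and $O(\eps^3)$ near $\Zeq$. We define $\cL$ on $Z_\eps$ by \eqref{L}, with $\hat R$ in place of $R$.

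\medskip\noindent{\bf Step 3. Curvature from the drift.}
Let $K$ generate the rotations of $S^2$ about $e$, and put $z_\eps=\hat g_\eps(K,y)$, so that $z_\eps=z$ for $\eps=0$. We have $R_\eps z_\eps=\eps K\lambda$, and the mean of $K\lambda$ is $\partial_\psi L$. It follows that
\begin{equation}\label{drift}
z_\eps\circ\Psi_\eps-z_\eps=\eps\delta+O(\eps^2),\qquad\bar\delta=\frac\pi2L'\pm F'\ \text{ for }z=0 .
\end{equation}
Thus {\it $L'$ and $\bar\delta$ have no common zero on the equator}. This is the reason for using two deformations.

Choose a $\Z_n$-invariant $\zeta$ with $R\zeta=\partial_\psi L-K\lambda$, and put $\tilde z=z_\eps+\eps\zeta$. Then
\begin{equation}\label{ztilde}
R_\eps\tilde z=\eps\,\partial_\psi L+O(\eps^2),\qquad R_\eps^2\tilde z=O(\eps^2).
\end{equation}
Let $\omega_\pm$ be the pull-back to $D_\pm$ of the $1$-form $\hat g_\eps(K,\cdot)$, and let $\tau(\theta)\not\equiv0$ be smooth with compact support in $(0,\pi/6)$. Given a $1$-form $\ell$ and a function $u$ on $M$, put
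\begin{gather*}
\omega=(1-h)\omega_-+h\omega_++\eps\ell,\qquad\omega'=\tau\tilde z\,d\theta,\\
k=-\omega^2-\omega'^2+\eps^2u\,g .
\end{gather*}

\begin{lem}\label{gain}
There are $\Z_n$-invariant $\ell$ and $u$, and a constant $\beta>0$, such that on $Z_\eps$
$$\cL k\ge\beta\eps^2-O(\eps z^2+\eps^2|z|+\eps^3).$$
\end{lem}

\begin{proof}
For $\eps=0$ the tensor $k$ restricts to $-z^2(d\varphi^2+\tau^2d\theta^2)$ on each torus, so $\cL k=0$. Hence $\cL k=O(\eps)$, and it suffices to work near $\Zeq$.

{\it (i) Choice of $\ell$.} Put $A=\omega(\hat R)$, $B=\omega(\pt)$ and $\Omega=\pt A-\hat RB$. Expanding \eqref{L} gives, up to $O(\eps^3)$,
\begin{equation}\label{exp}
\tfrac12\cL(-\omega^2)=\Omega^2+\pt A\,\hat RB-\hat RA\,\pt B+A\,\pt\Omega-B\,\hat R\Omega .
\end{equation}
We have $A=z+O(\eps)$. Up to $O(\eps^2)$ write
$$B=\eps B_1,\qquad\hat RA=\eps P_1,\qquad\pt A=\eps P_2,\qquad\Omega=\eps\Omega_1 .$$
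Since $[\hat R,\pt]=O(\eps^2)$, the form $P_1d\varphi+P_2d\theta$ is closed on each torus. By \eqref{drift},
$$\Omega_1=P_2-\partial_\varphi B_1=h'\delta+d\ell(\pt,\partial_\varphi).$$

Let $q\perp e$, and measure $\varphi$ on $\TT_q$ from $e$. The four fixed points have $\varphi\in\frac\pi2\Z$. Since $n$ is even, $\bar\delta(-q)=\bar\delta(q)$, so $h'\delta$ has mean $2\bar\delta/\pi$ on $\TT_q$. Let $\nu(\varphi)$ be an even $\pi$-periodic function with mean $1$ which vanishes near $\frac\pi2\Z$. The form
$$\bigl(\tfrac2\pi\bar\delta\,\nu-h'\delta\bigr)\,d\theta\wedge d\varphi$$
has integral zero and compact support in the torus minus the fixed points. So it has a compactly supported primitive there, which can be chosen smoothly in $q$. These punctured tori are disjoint, and they foliate the smooth part of the hypersurface $\det(p_1,p_2,e)=0$. We extend the primitives to a $1$-form $\ell$ on $M$ vanishing near the fixed points, and average it over $\Z_n$. Then on $\Zeq$
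$$\Omega_1=\tfrac2\pi\bar\delta\,\nu(\varphi),\qquad\text{so}\qquad\pt\Omega_1=0 .$$

{\it (ii) The means.} The coefficient of $\eps$ in \eqref{exp} is $z\,\pt\Omega_1=O(z^2)$. On $\Zeq$ the coefficient of $\eps^2$ is
$$\Omega_1^2+(P_2\,\partial_\varphi B_1-P_1\,\pt B_1)-B_1\,\partial_\varphi\Omega_1 .$$
The middle term has mean zero on each torus, because $P_1d\varphi+P_2d\theta$ is closed. After integration by parts, the other two terms have the same mean as $\Omega_1P_2$. Now $\Omega_1$ depends only on $\varphi$, while the mean of $P_2$ over the circles $\varphi=\text{const}$ does not depend on $\varphi$, again by closedness. So the mean of $\Omega_1P_2$ is the product of the means, which is $(2\bar\delta/\pi)^2$.

By \eqref{ztilde},
$$\cL(-\omega'^2)=\tau^2R_\eps^2(\tilde z^2)=2\eps^2\tau^2L'^2+O(\eps^2|z|+\eps^3).$$
Altogether
$$\cL(-\omega^2-\omega'^2)=\eps^2\beta_1+O(\eps z^2+\eps^2|z|+\eps^3),$$
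where $\beta_1$ is a smooth $\Z_n$-invariant function whose mean $\bar\beta_1$ on each torus of $\Zeq$ is positive, by \eqref{drift}. Near the fixed points $B$, $\Omega$ and $\tau$ vanish identically, so $\beta_1=0$ there.

{\it (iii) Choice of $u$.} For $\eps=0$ we have $\cL(ug)=-\frac12\Delta u$, where $\Delta$ is the Laplacian of the torus. So we need $\beta_1-\frac12\Delta u>0$ on $\Zeq$.

Let $\beta_0>0$ be the minimum of $\bar\beta_1$. On each torus of $\Zeq$ solve
$$\tfrac12\Delta u_1=\beta_1-\bar\beta_1+\tfrac12\beta_0$$
off the four fixed points, with equal logarithmic poles at these points, and normalize $u_1$ to have mean zero. Then $u_1\to+\infty$ at the poles, uniformly in the torus, and $\beta_1-\frac12\Delta u_1\ge\frac12\beta_0$.

Let $r$ be the distance in $(M,g)$ from the set of fixed points. Choose $r_0$ small, so that $\beta_1=0$ for $r\le r_0$. Choose $N$ so large that $N-r^2>u_1+1$ near $r=r_0$. For $r\le r_0$ both $u_1$ and $N-r^2$ are strictly superharmonic on each torus. Hence so is their regularized minimum. Here we use a smooth concave non-decreasing function of two variables, with partial derivatives of sum $1$, which equals the minimum when the variables differ by at least $1$.

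Replace $u_1$ by this regularized minimum for $r\le r_0$. The new function satisfies the required inequality. It equals $N-r^2$ near the fixed points, so it extends smoothly to $M$. Its average over $\Z_n$ is the desired $u$.
\end{proof}

\medskip\noindent{\bf Step 4. Positivity.}
For $0\le\eta\le1$ consider the $\Z_n$-invariant metric
$$G=G_{t,\eps}+\eta\,t\,k,$$
and let $U$ be its reduced curvature along $Z_\eps$.

\begin{lem}\label{final}
Uniformly in $\eta$, for small $t,\eps\ge0$,
$$U=\eta t\,\cL k+t^2\bigl[Qz^2+O\bigl((t+\eta+\eps)z^2+\eps|z|+\eps^2\bigr)\bigr]+O(\eps^3+\eps^2z^2).$$
\end{lem}

\begin{proof}
The statement is local. For $\theta>\pi/3$ the form $\hat\sigma$ does not depend on $\theta$. For $\theta<5\pi/12$ we replace $\hat\sigma$ by $\sigma_\eps$ in all definitions. By \eqref{mis} this changes $G$ and $Z_\eps$ by $O(\eps^2)$, and by $O(\eps^3)$ near $z=0$. So it changes $U$ and $\cL k$ by $O(\eps^3+\eps^2z^2)$. We may therefore assume that $\hat\sigma$ is independent of $\theta$. Then $\cT$ is integrable, and its leaves are intrinsically flat for $G_{t,\eps}$.

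Let $\mathcal E$ be the locus $z=\eps=0$, with $t$ and $\eta$ arbitrary. It is a union of leaves. The restriction of $k$ to the leaves vanishes to second order along $\mathcal E$, and so do its derivatives along the leaves. Hence the Gauss curvature of the leaves for $G$ is $\eta t\,\cL k+t^2W_1$, where $\cL k$ and $W_1$ vanish to second order along $\mathcal E$.

The second fundamental form of the leaves vanishes for $t=0$, by \eqref{II}. It also vanishes on $\mathcal E$. Indeed, for $\eps=0$ the metric $G$ is $O(2)$-invariant, and each torus of $\Zeq$ is the fixed point set of a reflection in $O(2)$. Thus $\II$ is $t$ times a smooth tensor vanishing on $\mathcal E$. By the Gauss equation,
$$\sec_G|_{Z_\eps}=\eta t\,\cL k+t^2W_2,$$
with $W_2$ vanishing to second order along $\mathcal E$.

Next, the differential of $\sec_G$ at a point of $Z_\eps$ vanishes when $t=0$, and on $\mathcal E$. In directions tangent to $Z_\eps$ this follows from the last formula. In the directions of the Grassmann fibre it follows from the Codazzi equation. These directions span for $0<\theta<\pi/2$, and the remaining points follow by continuity. So the covector $r$ in \eqref{red} is also $t$ times a smooth covector vanishing on $\mathcal E$. Therefore
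$$U=\eta t\,\cL k+t^2W,$$
where $W$ is smooth in all variables and vanishes to second order along $\mathcal E$. By Proposition \ref{second}, $W=Qz^2$ for $t=\eps=\eta=0$. Taylor's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\eps=t^2$ and $Q_0=\min Q>0$. Lemmas \ref{gain} and \ref{final} give a constant $C_1$, independent of $t$ and $\eta$, such that
$$U\ge\eta\beta t^5+(Q_0-C_1\eta)t^2z^2-C_1\bigl(t^3z^2+t^4|z|+t^6\bigr).$$
Fix $\eta>0$ with $C_1\eta\le Q_0/2$. Since $2t^4|z|\le t^{1/2}(t^5+t^2z^2)$, the last term is $O(t^{1/2})(t^5+t^2z^2)$. Hence $U>0$ for all small $t>0$. As $G\to g$ smoothly when $t\to0$, the $\Z_n$-invariant metric $G$ has positive sectional curvature.
\end{proof}

\section{Odd order isometries}

A non-trivial irreducible real representation of a group of odd order is of complex type and has odd complex dimension. So a subgroup of $SO(5)$ of odd order is abelian of rank at most $2$. The next lemma requires no lower bound on the order. Its proof follows the use of Frankel's theorem in \cite[\S5]{Fa}.

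\begin{lem}\label{odd}
Let $M$ be a closed simply connected positively curved $4$-manifold with $\chi(M)=4$. Then every group $G$ of isometries of odd order is cyclic.
\end{lem}

\begin{proof}
The automorphism group of a unimodular form of rank $2$ has order $4$ or $8$, so $G$ acts trivially on homology. Let $H\subset G$ have prime order. Its fixed surfaces are orientable and positively curved, hence spheres, and there is at most one by Theorem \ref{fra}. By the Lefschetz formula, $H$ fixes either four points, or a sphere and two points. The normalizer of $H$ has odd order and permutes the four or two isolated points, so it fixes one of them.

Suppose $G$ contains $P\cong\Z_p\times\Z_p$. Then $P$ has a fixed point. By the isotropy representation, each fixed point of $P$ lies on exactly two spheres fixed by subgroups of order $p$. Let $H$ be one of these subgroups. Then $P$ fixes the two isolated fixed points of $H$, and exactly two points of its sphere. Thus $P$ has four fixed points, and there are four such spheres, belonging to four different subgroups. By Theorem \ref{fra} each of the six pairs of spheres meets, necessarily in a fixed point of $P$. But each of the four fixed points accounts for only one pair, a contradiction.

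So all Sylow subgroups of $G$ are cyclic. Then $G$ is metacyclic (cf.\ \cite[Chapter 5]{Wo}), and if $G\ne1$ it has a normal subgroup of prime order. By the first paragraph $G$ fixes a point, so it embeds in $SO(4)$ and is abelian. Hence it is cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $G$ act on $M$. By Synge's theorem $M$ is simply connected, so $2\le\chi(M)\le4$ by Theorem \ref{A}. If $\chi(M)\le3$, then $G$ acts trivially on homology because its order is odd, and (1.3.1) and (1.3.2) follow from (2.3.1) and (2.3.2). If $\chi(M)=4$, apply Lemma \ref{odd}.

Conversely, the groups in (1.3.1) act on the round $S^4$, those in (1.3.2) on $\CP^2$ with the Fubini--Study metric, and those in (1.3.3) on $S^2\times S^2$ with the metrics of Theorem \ref{B}.
\end{proof}

\begin{thebibliography}{CGS}

\bibitem[BH]{BH} S. Brendle and P.-K. Hung, {\it A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

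\bibitem[BQ]{BQ} D. Burago and H. Qiu, {\it Rigidity and positive curvature near product metrics on $S^2\times S^2$}, arXiv:2612.00394.

\bibitem[CGS]{CGS} L. F. Cavenaghi, B. Georgiev and L. D. Speran\c ca, {\it Positively curved submersion metrics on $S^2\times S^2$ through Cheeger deformations}, arXiv:2612.00352.

\bibitem[Ch]{Ch} J. Cheeger, {\it Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973).

\bibitem[CKS]{CKS} W. Chen, S. Kwasik and R. Schultz, {\it Finite symmetries of $S^4$}, Forum Math. 28 (2016).

\bibitem[Fa]{Fa} F. Fang, {\it Finite isometry groups of $4$-manifolds with positive sectional curvature}, Math. Z. 259 (2008); arXiv:math/0504504.

\bibitem[FW]{FW} F. Fang and Y. Wu, {\it Positively curved metrics on $S^2\times S^2$ via 2nd variation}, arXiv:2612.15031.

\bibitem[Fr]{Fr} T. Frankel, {\it Manifolds with positive curvature}, Pacific J. Math. 11 (1961).

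\bibitem[Fre]{Fre} M. Freedman, {\it The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[Gr]{Gr} M. Gromov, {\it Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981).

\bibitem[GW]{GW} K. Grove and B. Wilking, {\it A knot characterization and $1$-connected nonnegatively curved $4$-manifolds with circle symmetry}, Geom. Topol. 18 (2014).

\bibitem[HL]{HL} I. Hambleton and R. Lee, {\it Finite group actions on $P^2(\mathbb C)$}, J. Algebra 116 (1988).

\bibitem[He]{He} S. Helgason, {\it The Radon transform}, 2nd ed., Birkh\"auser, 1999.

\bibitem[Hi]{Hi} A. Hicks, {\it Group actions and the topology of nonnegatively curved $4$-manifolds}, Illinois J. Math. 41 (1997).

\bibitem[HK]{HK} W.-Y. Hsiang and B. Kleiner, {\it On the topology of positively curved $4$-manifolds with symmetry}, J. Differential Geom. 29 (1989).

\bibitem[KL]{KL} J. H. Kim and H. K. Lee, {\it On non-negatively curved $4$-manifolds with discrete symmetry}, Acta Math. Hungar. 125 (2009).

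\bibitem[Kl]{Kl} B. Kleiner, {\it Riemannian four-manifolds with nonnegative curvature and continuous symmetry}, thesis, Berkeley, 1990.

\bibitem[Mc]{Mc} M. McCooey, {\it Symmetry groups of four-manifolds}, Topology 41 (2002).

\bibitem[Mi]{Mi} H. Minkowski, {\it Zur Theorie der positiven quadratischen Formen}, J. Reine Angew. Math. 101 (1887).

\bibitem[Mu]{Mu} M. M\"uter, {\it Kr\"ummungserh\"ohende Deformationen mittels Gruppenaktionen}, thesis, M\"unster, 1987.

\bibitem[SY]{SY} C. Searle and D. Yang, {\it On the topology of non-negatively curved simply connected $4$-manifolds with continuous symmetry}, Duke Math. J. 74 (1994).

\bibitem[Wi]{Wi} D. Wilczy\'nski, {\it Group actions on the complex projective plane}, Trans. Amer. Math. Soc. 303 (1987).

\bibitem[Wo]{Wo} J. Wolf, {\it Spaces of constant curvature}, McGraw-Hill, 1967.

\bibitem[Ya]{Ya} D. Yang, {\it On the topology of nonnegatively curved simply connected $4$-manifolds with discrete symmetry}, Duke Math. J. 74 (1994).

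\end{thebibliography}

\end{document}
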